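\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{Main}{Main Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{Question}[Lemma]{Question}
\newcommand{\F}{\mathcal F}
\newcommand{\Pt}{\mathcal P}
\newcommand{\Nt}{\mathcal N}
\newcommand{\E}{\mathbb E}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}
\title{On the cotype of Lipschitz-free $p$-spaces for $0<p\le 1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lipschitz-free space over the $\alpha$-snowflake of any metric space has cotype $2/(1-\alpha)$, and that no Banach space containing the $\alpha$-snowflake of $c_0$ has a better cotype. We deduce that the sharp metric cotype conjecture of Mendel and Naor fails for every $q>2$. We construct a Banach space of cotype $q$ for all $q>2$ that contains every separable metric space coarsely and uniformly, and a Banach space of cotype $2$ with respect to which there are no expanders. For $0<p<1$ we prove that the Lipschitz-free $p$-space over any metric space has cotype $2$. Hence Ribe's theorem fails for Lipschitz isomorphisms of quasi-Banach spaces.
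\end{abstract}
\maketitle

\section{Introduction and background}\noindent
Cotype measures how far a space is from containing the spaces $\ell_\infty^n$. Recall that a quasi-Banach space $Y$ has \emph{cotype} $q\in[2,\infty)$ if there is $C$ such that
\[
\Big(\sum_{j=1}^n\|y_j\|^q\Big)^{1/q}\le C\,\E\Big\|\sum_{j=1}^n\varepsilon_jy_j\Big\|
\]
for all finite families in $Y$, where the $\varepsilon_j$ are independent random signs. By Ribe's theorem \cite{Ribe}, uniformly homeomorphic Banach spaces have the same finite-dimensional subspaces up to a constant, and so the same cotype. It is less clear what cotype says about nonlinear embeddings.

A map $f$ from a metric space into $Y$ is a \emph{coarse embedding} if
\[
\rho_1(d(x,y))\le\|f(x)-f(y)\|\le\rho_2(d(x,y))
\]
for nondecreasing functions $\rho_1,\rho_2$ with $\rho_1(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if it is injective and both $f$ and $f^{-1}$ are uniformly continuous. Mendel and Naor \cite{MN08} proved that $c_0$ has no embedding of either kind into a Banach space with finite cotype and nontrivial type. Their work left the following question open.

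\begin{Question}\label{q:1}
Does $c_0$ embed coarsely or uniformly into some Banach space of finite cotype?
\end{Question}

Their tool was metric cotype. They showed that a Banach space $Y$ has cotype $q$ if and only if there is $\Gamma$ such that, for every $n$, some even $m$ satisfies
\begin{equation}\label{eq:MN}
\sum_{j=1}^n\E\big\|f(x+\tfrac m2e_j)-f(x)\big\|^q\le\Gamma^qm^q\,\E\|f(x+\eta)-f(x)\|^q
\end{equation}
for all $f\colon\mathbb Z_m^n\to Y$. Here $x\in\mathbb Z_m^n$ and $\eta\in\{-1,0,1\}^n$ are uniformly distributed. One can take $m\lesssim n^{1+1/q}$ in general \cite{GMN}, and $m\lesssim n^{1/q}$ if $Y$ has nontrivial type \cite{MN08}. The \emph{sharp metric cotype conjecture} predicts a positive answer to the next question.

\begin{Question}[see \cite{MN08,GMN,EMN}]\label{q:2}
Does every Banach space of cotype $q$ satisfy \eqref{eq:MN} with $m\lesssim n^{1/q}$?
\end{Question}

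A sequence of finite connected regular graphs of fixed degree and unbounded size is an \emph{expander with respect to $Y$} if, for $Y$-valued functions $f$, the average of $\|f(x)-f(y)\|^2$ over all pairs is at most a fixed multiple of its average over the edges. Such sequences exist if $Y$ has nontrivial type \cite{Laf}, or if it has finite cotype and an unconditional basis \cite{Oz}.

\begin{Question}[see \cite{MN14}]\label{q:3}
Are there expanders with respect to every Banach space of finite cotype?
\end{Question}

We approach these questions through Lipschitz-free spaces. Let $0<p\le1$ and let $(M,d)$ be a $p$-metric space, meaning that $d^p$ is a metric. Let $\Pt(M)$ be the space of finitely supported real functions on $M$ with sum zero, and let $\delta_x$ be the indicator function of $\{x\}$. The \emph{Lipschitz-free $p$-space} $\F_p(M)$ is the completion of $\Pt(M)$ under
\begin{equation}\label{eq:free}
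\|\mu\|^p=\inf\Big\{\sum_i|b_i|^pd(x_i,y_i)^p:\ \mu=\sum_ib_i(\delta_{x_i}-\delta_{y_i})\Big\};
\end{equation}
see \cite{AK} and \cite[Proposition 4.1 and Theorem 4.10]{AACD}. For a base point $o$, the map $x\mapsto\delta_x-\delta_o$ embeds $M$ isometrically into $\F_p(M)$. We write $\F=\F_1$. The norm of $\F(M)$ is the supremum of $\langle\mu,\varphi\rangle=\sum_x\mu(x)\varphi(x)$ over the $1$-Lipschitz functions $\varphi$.

If $M$ is a metric space, then $\F(M)$ is the Banach envelope of $\F_p(M)$, and Albiac and Ansorena \cite{AA} proved that the envelope map is one-to-one. The two spaces are nevertheless very different. Indeed, $\F(c_0)$ contains $c_0$ \cite{GK}, whereas Albiac, Ansorena and C\'uth \cite{AAC} showed that $\F_p(M)$ contains no infinite-dimensional Banach space if $p<1$. Similarly, Kalton \cite{K} proved that the free space over a \emph{snowflake} $(M,d^\alpha)$, $0<\alpha<1$, has the Schur property. These results concern infinite sequences and do not exclude uniform copies of $\ell_\infty^n$. Our theorem does.

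\begin{Main}\leavevmode
\begin{enumerate}
\item[(i)] Let $0<\alpha<1$. For every metric space $(M,d)$, the Banach space $\F(M,d^\alpha)$ has cotype $2/(1-\alpha)$. Conversely, if $(c_0,\|\cdot\|^\alpha)$ bi-Lipschitz embeds into a Banach space of cotype $q$, then $q\ge2/(1-\alpha)$.
\item[(ii)] There is a separable Banach space, of cotype $q$ for all $q>2$, into which every separable metric space embeds both coarsely and uniformly.
\item[(iii)] There is a Banach space of cotype $2$ into which every connected graph of bounded degree embeds coarsely, with $\rho_1,\rho_2$ depending only on the bound on the degrees.
\item[(iv)] Let $0<p<r\le1$. Then $\F_p(M)$ has cotype $2$ for every $r$-metric space $M$, and in particular for every metric space.
\end{enumerate}
\end{Main}

Part (ii) answers Question~\ref{q:1} in the positive.

Part (i) answers Question~\ref{q:2} in the negative for every $q>2$. Put $\alpha=1-2/q$. The space $Y=\F(C[0,1],\|\cdot\|^\alpha)$ has cotype $q$ and contains an isometric copy of the $\alpha$-snowflake of $\mathbb Z_m^n$ with its $\ell_\infty$ metric. For this embedding \eqref{eq:MN} gives $n(m/2)^{q-2}\le\Gamma^qm^q$, so $m\gtrsim\sqrt n$.

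Part (iii) answers Question~\ref{q:3} in the negative, already for cotype $2$. For the embeddings it provides, the average over the edges stays bounded. The average over all pairs is unbounded, because balls of a fixed radius have bounded size.

Finally, part (iv) shows that finite cotype is not a Lipschitz invariant of separable quasi-Banach spaces. Identify $c_0$ with its canonical copy $\delta(c_0)\subset\F_p(c_0)$, and let $\beta\colon\F_p(c_0)\to c_0$ linearize the identity. As in \cite{GK,AK}, the map $\mu\mapsto(\beta\mu,\mu-\delta(\beta\mu))$ is a Lipschitz isomorphism of $\F_p(c_0)$ onto $c_0\oplus\ker\beta$. For $p<1$ the first space has cotype $2$, while the second contains $c_0$.

We do not decide whether $c_0$ embeds coarsely into a Banach space of cotype exactly $2$, nor whether (iv) holds for $r=p$.

\section{Preparatory results}\noindent
Let $M$ be a metric space. For $s>0$ we use the bounded Lipschitz norm
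\[
K_s(\mu)=\sup\{\langle\mu,\varphi\rangle:\ \|\varphi\|_\infty\le1,\ \Lip(\varphi)\le1/s\},\qquad\mu\in\Pt(M).
\]
It is nonincreasing in $s$. Testing with $\max\{-1,1-d(x,\cdot)/s\}$ shows that
\begin{equation}\label{eq:mol}
K_s(\delta_x-\delta_y)=\min\{2,d(x,y)/s\}.
\end{equation}
Our first lemma is a cotype $2$ inequality for these norms, paid for by a change of scale. It uses the imaginary Riesz products of Salem and Zygmund \cite{SZ}.

\begin{Lemma}\label{lem:riesz}
Let $\mu_1,\dots,\mu_n\in\Pt(M)$ and let $a_j>0$ satisfy $\sum_ja_j^2=1$. Then, for all $s>0$,
\[
\sum_ja_jK_{s/a_j}(\mu_j)\le\sqrt e\;\E K_s\Big(\sum_j\varepsilon_j\mu_j\Big).
\]
\end{Lemma}

\begin{proof}
Take real functions $\varphi_j$ with $\|\varphi_j\|_\infty\le1$ and $\Lip(\varphi_j)\le a_j/s$, and put
\[
\psi_\varepsilon=\operatorname{Im}\prod_{j=1}^n(1+i\varepsilon_ja_j\varphi_j).
\]
Any product of these factors with distinct indices, each evaluated at any point, has modulus at most $\prod_j(1+a_j^2)^{1/2}\le\sqrt e$. Thus $\|\psi_\varepsilon\|_\infty\le\sqrt e$. Changing one factor at a time gives
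\[
\Lip(\psi_\varepsilon)\le\sqrt e\sum_ja_j\Lip(\varphi_j)\le\sqrt e/s.
\]
By independence, $\E(\varepsilon_j\psi_\varepsilon)=a_j\varphi_j$. Therefore
\[
\sum_ja_j\langle\mu_j,\varphi_j\rangle=\E\Big\langle\sum_j\varepsilon_j\mu_j,\psi_\varepsilon\Big\rangle\le\sqrt e\;\E K_s\Big(\sum_j\varepsilon_j\mu_j\Big).
\]
Take the supremum over the $\varphi_j$.
\end{proof}

Averaging over the scales absorbs the change of scale. Given a measurable $w\colon(0,\infty)\to(0,\infty)$ with $\int_0^\infty\min\{1,1/s\}w(s)\,ds/s<\infty$, define a norm on $\Pt(M)$ by
\[
N_w(\mu)=\int_0^\infty K_s(\mu)\,w(s)\,\frac{ds}s.
\]

\begin{Proposition}\label{prop:weight}
Let $0<\alpha<1$, and suppose that $w(\lambda s)\le C\lambda^\alpha w(s)$ for all $\lambda\ge1$ and $s>0$. Then the completion of $(\Pt(M),N_w)$ has cotype $q=2/(1-\alpha)$ with constant $C\sqrt e$.
\end{Proposition}

\begin{proof}
Let $\mu_1,\dots,\mu_n\in\Pt(M)$ be nonzero. The exponent conjugate to $q$ is $2/(1+\alpha)$. Hence there are $a_j>0$ with $\sum_ja_j^2=1$ and
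\[
\sum_ja_j^{1+\alpha}N_w(\mu_j)=\Big(\sum_jN_w(\mu_j)^q\Big)^{1/q}.
\]
Since $w(a_ju)\ge C^{-1}a_j^\alpha w(u)$,
\[
\int_0^\infty a_jK_{s/a_j}(\mu_j)\,w(s)\frac{ds}s=a_j\int_0^\infty K_u(\mu_j)\,w(a_ju)\frac{du}u\ge\frac{a_j^{1+\alpha}}CN_w(\mu_j).
\]
It remains to integrate the inequality of Lemma~\ref{lem:riesz} against $w(s)\,ds/s$.
\end{proof}

On graphs of bounded degree the change of scale can be made independent of $n$. Below, the $g_j$ are independent standard Gaussian variables and $|\cdot|$ is the Euclidean norm.

\begin{Lemma}\label{lem:graph}
For every $\Delta\ge2$ there is $t_0\ge2$ with the following property. If $M$ is a connected graph with degrees at most $\Delta$, then for all $t\ge t_0$ and $\mu_1,\dots,\mu_n\in\Pt(M)$,
\[
\Big(\sum_jK_{t^2}(\mu_j)^2\Big)^{1/2}\le2e\;\E K_t\Big(\sum_jg_j\mu_j\Big).
\]
\end{Lemma}

\begin{proof}
Put $\theta(t)=2\Delta^{2t+1}e^{-t^2/4}$, and choose $t_0\ge2$ so that $2e\sqrt{\theta(t)}\le1/(4t^2)$ for $t\ge t_0$. Call $\Phi\colon M\to\ell_2^n$ \emph{admissible} if $|\Phi|\le1$ and $\Lip(\Phi)\le t^{-2}$. Let $V<\infty$ be the supremum of $\sum_j\langle\mu_j,\Phi_j\rangle$ over the admissible maps. Taking $\Phi_j=a_j\varphi_j$ with $\sum_ja_j^2=1$ shows that $V$ dominates the left-hand side of the asserted inequality.

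Fix an admissible $\Phi$. The map $\widetilde\Phi=(\Phi,\sqrt{2-|\Phi|^2})$ into $\ell_2^{n+1}$ has constant norm $\sqrt2$ and Lipschitz constant at most $\sqrt2\,t^{-2}$. Define random functions
\[
G=\sum_{j=1}^{n+1}g_j\widetilde\Phi_j,\qquad u=\sin G,\qquad\psi(x)=\inf_{y\in M}\Big(u(y)+\frac{d(x,y)}t\Big).
\]
Then $\|\psi\|_\infty\le1$ and $\Lip(\psi)\le1/t$. Gaussian integration by parts gives $\E(g_ju)=\Phi_j\,\E\cos G=\Phi_j/e$ for $j\le n$.

If $\psi(x)\ne u(x)$, there is $y$ with $u(x)-u(y)>d(x,y)/t$. Then $d(x,y)<2t$, and $G$ varies by more than $1/t$ along some edge of a geodesic from $x$ to $y$. At most $\Delta^{2t+1}$ edges lie on geodesics from $x$ of length less than $2t$. The increment of $G$ along each of them is a centered Gaussian variable of variance at most $2t^{-4}$. Hence $\mathbb P(\psi(x)\ne u(x))\le\theta(t)$.

Put $\Psi_j=e\,\E(g_j(u-\psi))$ for $j\le n$. By Bessel's inequality,
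\[
|\Psi(x)|\le2e\sqrt{\theta(t)}\le1/(4t^2).
\]
As distinct vertices are at distance at least $1$, the map $2\Psi$ is admissible. Since $\Phi_j=e\,\E(g_j\psi)+\Psi_j$, we obtain
\[
\sum_j\langle\mu_j,\Phi_j\rangle\le e\,\E K_t\Big(\sum_jg_j\mu_j\Big)+\frac V2.
\]
Take the supremum over $\Phi$.
\end{proof}

For $p<1$ scalar functions no longer compute the norm. Instead we construct a single transport plan for a vector-valued function. For the rest of this section, $(M,d)$ is a finite metric space and $p,\alpha\in(0,1)$.

A \emph{charge} is a map $\mu\colon M\to\ell_2^n$ with sum zero. Put $\mu(S)=\sum_{x\in S}\mu(x)$, $W(\mu)=\sum_x|\mu(x)|^p$ and
\[
\cost(\mu)=\inf\Big\{\sum_i|v_i|^pd(x_i,y_i)^\alpha:\ \mu=\sum_i(\delta_{x_i}-\delta_{y_i})v_i,\ v_i\in\ell_2^n\Big\}.
\]
For $\pi\colon M\to M$, the charge $\pi_*\mu$ is defined by $\pi_*\mu(S)=\mu(\pi^{-1}S)$.

A \emph{network} is a finite family $\Nt=(A_i,w_i)_i$ of nonempty subsets of $M$ with weights $w_i\ge0$. A set $S$ \emph{splits} $A$ if both $A\cap S$ and $A\setminus S$ are nonempty. We say that $\Nt$ \emph{dominates} $\mu$ if
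\[
|\mu(S)|^p\le\sum_{i:\ S\text{ splits }A_i}w_i\qquad\text{for all }S\subset M.
\]
Set $m_s(\Nt)=\sum_iw_i\min\{1,\diam(A_i)/s\}$.

Fix $R\ge e$ so large that, with $\tau=R^{-1/(1-p)}$ and $\ell=\log(1/\tau)$,
\begin{equation}\label{eq:R}
R^{1-\alpha}-1\ge400\,\ell.
\end{equation}
Note that $\ell\ge1$, $\tau\le1/2$ and $R\ge16\ell$. Call $\Nt$ \emph{$s$-fine} if every $A_i$ with more than two points has diameter at most $4s/R$. The next proof uses random balls with truncated exponential radii, as in Bartal \cite{Ba}.

\begin{Lemma}\label{lem:step}
Suppose that $\Nt$ is $s$-fine and dominates $\mu$. Put
\[
B=48\ell\,m_s(\Nt)+W(\mu)/R.
\]
There are a map $\pi\colon M\to M$ moving no point by more than $2s$, and an $Rs$-fine network $\Nt'$ dominating $\pi_*\mu$, such that
\[
W(\pi_*\mu)\le B,\qquad m_t(\Nt')\le m_t(\Nt)+4sB/t\quad(t>0).
\]
\end{Lemma}

\begin{proof}
All balls are closed. Let $\omega(x)=\sum_{d(x,y)\le s}|\mu(y)|^p$, and call $x$ \emph{heavy} if $|\mu(x)|^p>\tau\omega(x)$. A set of diameter at most $s$ contains fewer than $1/\tau$ heavy points. Indeed, if it contains $k\ge1$ of them and $T$ is the sum of their values $|\mu(x)|^p$, then $T>k\tau T$.

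\emph{Clusters around heavy points.} Enumerate the heavy points as $x_1,x_2,\dots$. Put $\lambda=4\ell/s$. Choose independent radii $u_k$ with density $\lambda e^{-\lambda u}/(1-\tau)$ on $[0,s/4]$. Let $C_k$ be the ball of center $x_k$ and radius $u_k$ with the earlier balls removed. Let $\nu(A)$ be the number of sets $C_k$ that split $A$. We claim that
\begin{equation}\label{eq:split}
\E\,\nu(A_i)\le48\ell\min\{1,\diam(A_i)/s\}.
\end{equation}
Write $A=A_i$ and $h=\diam A$. If $h>1/\lambda$, then $A$ has two points, so $\nu(A)\le2$ and \eqref{eq:split} holds.

Suppose $h\le1/\lambda$. Let $A^k$ be the part of $A$ outside the first $k-1$ balls. Say that step $k$ \emph{cuts} if the $k$th ball splits $A^k$, and \emph{finishes} if $A^k$ is nonempty and contained in that ball. At most one step finishes, and $\nu(A)=0$ if no step cuts. Thus $\nu(A)$ is at most twice the number of cuts. Only heavy points within $s/4$ of $A$ can cut. They form a set of diameter at most $s$, so there are fewer than $1/\tau$ of them.

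Condition on the earlier radii and assume $A^k\ne\emptyset$. Let $a\le b$ be the least and greatest distances from $x_k$ to $A^k$, each truncated at $s/4$. Then $b-a\le h$ and $\mathbb P(\text{finish})=(e^{-\lambda b}-\tau)/(1-\tau)$, so
\[
\mathbb P(\text{cut})=\frac{e^{-\lambda a}-e^{-\lambda b}}{1-\tau}\le2\lambda h\,\big(\mathbb P(\text{finish})+2\tau\big).
\]
Summing over the relevant $k$, the expected number of cuts is at most $6\lambda h$. This proves \eqref{eq:split}. Fix radii for which
\[
Z:=\sum_iw_i\,\nu(A_i)\le48\ell\,m_s(\Nt).
\]
Define $\sigma(y)=x_k$ for $y\in C_k$, and $\sigma(y)=y$ on $L=M\setminus\bigcup_kC_k$. If $\nu(A)=0$, then $\sigma(A)$ is a singleton or equals $A$. Hence, in all cases,
\begin{equation}\label{eq:diam}
\diam\sigma(A)\le\diam A+\tfrac s2\min\{1,\nu(A)\}.
\end{equation}

\emph{The remaining points.} Run through $M$ in decreasing order of $\omega$, and select a point if it is farther than $2s$ from all those already selected. The balls of radius $s$ around the selected points $z$ are disjoint, so $\sum_z\omega(z)\le W(\mu)$. Assign to each $y\in L$ a selected $z$ with $d(y,z)\le2s$ and $\omega(z)\ge\omega(y)$. Let $L_z$ be the set of points assigned to $z$, and put $c_z=(\sum_{y\in L_z}|\mu(y)|)^p$. No point of $L$ is heavy, so
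\[
c_z\le(\tau\omega(z))^{1-p}\Big(\sum_{y\in L_z}|\mu(y)|^p\Big)^p.
\]
H\"older's inequality yields $\sum_zc_z\le\tau^{1-p}W(\mu)=W(\mu)/R$.

\emph{Conclusion.} Let $\pi=\sigma$ off $L$ and $\pi=z$ on $L_z$. Let $\Nt'$ consist of the pairs $(\sigma(A_i),w_i)$ and $(L_z\cup\{z\},c_z)$. The first family dominates $\sigma_*\mu$. The second dominates $\pi_*\mu-\sigma_*\mu$, because
\[
(\pi_*\mu-\sigma_*\mu)(S)=\sum_z\sum_{y\in L_z}(\chi_S(z)-\chi_S(y))\mu(y).
\]
So $\Nt'$ dominates $\pi_*\mu$. We also have
\[
W(\pi_*\mu)\le\sum_k|\mu(C_k)|^p+\sum_zc_z\le Z+W(\mu)/R\le B.
\]
The sets $L_z\cup\{z\}$ have diameter at most $4s$. Together with \eqref{eq:diam}, this shows that $\Nt'$ is $Rs$-fine and that
\[
m_t(\Nt')\le m_t(\Nt)+\frac s{2t}Z+\frac{4s}t\sum_zc_z\le m_t(\Nt)+\frac{4sB}t.\qedhere
\]
\end{proof}

\begin{Proposition}\label{prop:route}
There is $C=C(p,\alpha)$ such that, whenever a network $\Nt=(A_i,w_i)_i$ of sets with at most two points dominates a charge $\mu$,
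\[
\cost(\mu)\le C\sum_iw_i\diam(A_i)^\alpha.
\]
\end{Proposition}

\begin{proof}
Fix $s_0>0$ and put $s_k=R^ks_0$. Starting from $\mu_0=\mu$ and $\Nt_0=\Nt$, apply Lemma~\ref{lem:step} at the scales $s_0,s_1,\dots$. We obtain charges $\mu_k$, networks $\Nt_k$ and numbers $B_k=48\ell\,m_{s_k}(\Nt_k)+W(\mu_k)/R$ with
\[
W(\mu_{k+1})\le B_k,\qquad m_{s_k}(\Nt_k)\le m_{s_k}(\Nt)+4\sum_{j<k}R^{j-k}B_j.
\]
Hence, for $k\ge1$,
\[
B_k\le48\ell\,m_{s_k}(\Nt)+193\ell\sum_{j<k}R^{j-k}B_j.
\]
Summing two geometric series gives $\sum_ks_k^\alpha\min\{1,h/s_k\}\le C_1h^\alpha$ for all $h\ge0$, where $C_1$ depends only on $R$ and $\alpha$. Put $Q=\sum_iw_i\diam(A_i)^\alpha$ and $\Sigma_J=\sum_{k\le J}s_k^\alpha B_k$. Then
\[
\Sigma_J\le48\ell C_1Q+s_0^\alpha W(\mu)+\frac{193\ell}{R^{1-\alpha}-1}\Sigma_J.
\]
By \eqref{eq:R} the last coefficient is at most $1/2$. Therefore
\[
\sum_{k\ge0}s_k^\alpha W(\mu_k)\le s_0^\alpha W(\mu)+2R^\alpha\big(48\ell C_1Q+s_0^\alpha W(\mu)\big).
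\]
In particular $W(\mu_k)\to0$. Now $\cost(\mu_k-\mu_{k+1})\le(2s_k)^\alpha W(\mu_k)$, and moving everything to one point shows that $\cost(\mu_k)\le\diam(M)^\alpha W(\mu_k)$. By subadditivity, $\cost(\mu)\le2\sum_ks_k^\alpha W(\mu_k)$. Let $s_0\to0$.
\end{proof}

\section{Proof of Main Theorem}\noindent
We treat the four parts in order.

\begin{proof}[Proof of \textup{(i)}]
Let $w(s)=s^\alpha$. By Proposition~\ref{prop:weight}, the first assertion follows once we show that $N_w$ is equivalent to the norm of $\F(M,d^\alpha)$. By \eqref{eq:mol},
\[
N_w(\delta_x-\delta_y)=c_\alpha d(x,y)^\alpha,\qquad c_\alpha=\frac{2^{1-\alpha}}{\alpha(1-\alpha)}.
\]
So $N_w\le c_\alpha\|\cdot\|$ by \eqref{eq:free}.

For the reverse estimate we use the usual decomposition of a H\"older function. Let $\varphi$ be $1$-Lipschitz for $d^\alpha$, and for $k\in\mathbb Z$ set
\[
\varphi_k(x)=\inf_y\big(\varphi(y)+2^{k(\alpha-1)}d(x,y)\big).
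\]
Then $0\le\varphi-\varphi_k\le2^{k\alpha}$, and $\varphi_k$ is $2^{k(\alpha-1)}$-Lipschitz for $d$. Thus $\varphi_k-\varphi_{k+1}$ is bounded by $2\cdot2^{k\alpha}$ and has Lipschitz constant at most $2\cdot2^{k\alpha}2^{-k}$. For $\mu\in\Pt(M)$, the numbers $\langle\mu,\varphi_k\rangle$ tend to $\langle\mu,\varphi\rangle$ as $k\to-\infty$ and to $0$ as $k\to\infty$. Since $K_s$ is nonincreasing in $s$,
\[
\langle\mu,\varphi\rangle\le2\sum_{k\in\mathbb Z}2^{k\alpha}K_{2^k}(\mu)\le\frac4{\log2}N_w(\mu).
\]
This proves the equivalence.

For the converse, let $Y$ have cotype $q$ with constant $C$. Suppose that $f\colon c_0\to Y$ satisfies
\[
\|x-y\|^\alpha\le\|f(x)-f(y)\|\le D\|x-y\|^\alpha,
\]
and restrict $f$ to $\ell_\infty^n$. Let $k(u)=\cos^2(\pi u/2)\chi_{[-1,1]}(u)$ and $\kappa(x)=\prod_jk(x_j)$. Then $\kappa$ is a $C^1$ probability density supported in the unit ball. Under this density the variables $(k'/k)(x_j)$ are independent and centered, with variance $\pi^2$. Hence the directional derivatives satisfy $\|\partial_\varepsilon\kappa\|_{L_1}\le\pi\sqrt n$ for every $\varepsilon\in\{-1,1\}^n$.

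The function $g=f*\kappa$ is $C^1$, and $\|g-f\|_\infty\le D$. Fix $\varepsilon$, put $t=n^{-1/2}$ and define $f_\varepsilon(x)=t^{-1}\int_0^tf(x+u\varepsilon)\,du$. Then $\|f-f_\varepsilon\|_\infty\le Dt^\alpha$ and $\|\partial_\varepsilon f_\varepsilon\|_\infty\le Dt^{\alpha-1}$. Consequently
\[
\|\partial_\varepsilon g\|_\infty\le\|(\partial_\varepsilon f_\varepsilon)*\kappa\|_\infty+\|(f-f_\varepsilon)*\partial_\varepsilon\kappa\|_\infty\le(1+\pi)Dn^{(1-\alpha)/2}.
\]
As $\partial_\varepsilon g=\sum_j\varepsilon_j\partial_jg$, the cotype inequality gives, at every $x$,
\[
\frac1n\sum_j\|\partial_jg(x)\|\le(1+\pi)CD\,n^{(1-\alpha)/2-1/q}.
\]
Let $L=(2D+1)^{1/\alpha}$. Then $\|g(x+Le_j)-g(x)\|\ge L^\alpha-2D=1$ for all $x$ and $j$. So the average of each $\|\partial_jg\|$ over $[0,L]^n$ is at least $1/L$. Letting $n\to\infty$, we get $1/q\le(1-\alpha)/2$.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
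Let $M=C[0,1]$, which contains every separable metric space isometrically. Take $w(s)=(1+\log^+(1/s))^{-2}$. For $\lambda\ge1$ we have
\[
w(\lambda s)\le(1+\log\lambda)^2w(s).
\]
So Proposition~\ref{prop:weight} applies for every $\alpha\in(0,1)$, and the completion $Y$ of $(\Pt(M),N_w)$ has cotype $q$ for all $q>2$. By \eqref{eq:mol},
\[
N_w(\delta_x-\delta_y)=\rho(d(x,y)),\qquad\rho(t)=\int_0^\infty\min\{2,t/s\}\,w(s)\frac{ds}s.
\]
The function $\rho$ is strictly increasing and vanishes at $0$. It is continuous by dominated convergence, and $\rho(t)\ge\log t$ for $t\ge1$. Hence $x\mapsto\delta_x-\delta_0$ is both a coarse and a uniform embedding. Its range is separable and spans a dense subspace, so $Y$ is separable.
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
Let $M$ be a connected graph with degrees at most $\Delta$. Take $t_0$ from Lemma~\ref{lem:graph}, put $t_{k+1}=t_k^2$, and define
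\[
N(\mu)=\|\mu\|_{\ell_1(M)}+\sum_{k\ge0}K_{t_k}(\mu).
\]
By \eqref{eq:mol}, for $x\ne y$,
\[
N(\delta_x-\delta_y)=2+\sum_{k\ge0}\min\{2,d(x,y)/t_k\}.
\]
This is a finite, nondecreasing and unbounded function of $d(x,y)$ that depends only on $\Delta$.

We have $K_{t_0}\le\|\cdot\|_{\ell_1}$ and
\[
\Big(\sum_j\|\mu_j\|_{\ell_1}^2\Big)^{1/2}\le\sum_x\Big(\sum_j\mu_j(x)^2\Big)^{1/2}=\sqrt{\frac\pi2}\;\E\Big\|\sum_jg_j\mu_j\Big\|_{\ell_1}.
\]
Apply Lemma~\ref{lem:graph} to the terms $K_{t_{k+1}}$, $k\ge0$. Minkowski's inequality then gives
\[
\Big(\sum_jN(\mu_j)^2\Big)^{1/2}\le2e\;\E N\Big(\sum_jg_j\mu_j\Big).
\]
The constant does not depend on $M$ or $\Delta$. By Minkowski's inequality again, the same estimate holds in the $\ell_1$-sum $Y$ of the completions of these spaces, taken over all $\Delta$ and all isomorphism classes of $M$. A Banach space that satisfies the cotype $2$ inequality with Gaussian variables in place of signs has cotype $2$ \cite{MP}. So $Y$ is as required.
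\end{proof}

\begin{proof}[Proof of \textup{(iv)}]
Let $(M,d)$ be an $r$-metric space. We will apply Proposition~\ref{prop:route} to the metric $d^r$ with $\alpha=p/r<1$. Note that $(d^r)^\alpha=d^p$.

Fix $\mu_1,\dots,\mu_n\in\Pt(M)$ and write $\mu_\varepsilon=\sum_j\varepsilon_j\mu_j$. For each $\varepsilon\in\{-1,1\}^n$ use \eqref{eq:free} to choose an expansion
\[
\mu_\varepsilon=\sum_ib_{\varepsilon,i}(\delta_{x_{\varepsilon,i}}-\delta_{y_{\varepsilon,i}}),\qquad\sum_i|b_{\varepsilon,i}|^pd(x_{\varepsilon,i},y_{\varepsilon,i})^p\le2\|\mu_\varepsilon\|^p.
\]
Let $M_0$ be a finite set containing all these points and the supports of the $\mu_j$. Regard $\mu=(\mu_1,\dots,\mu_n)$ as a charge on $M_0$. By Khintchine's inequality there is $c_p$ such that, for all $S\subset M_0$,
\[
|\mu(S)|^p\le c_p\,\E|\mu_\varepsilon(S)|^p\le c_p2^{-n}\sum|b_{\varepsilon,i}|^p,
\]
where the last sum is over the pairs $(\varepsilon,i)$ for which $S$ splits $\{x_{\varepsilon,i},y_{\varepsilon,i}\}$. Thus these sets, with weights $c_p2^{-n}|b_{\varepsilon,i}|^p$, form a network that dominates $\mu$. Proposition~\ref{prop:route} yields
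\[
\cost(\mu)\le2Cc_p\,\E\|\mu_\varepsilon\|^p.
\]

Now consider any representation $\mu=\sum_i(\delta_{x_i}-\delta_{y_i})v_i$. Its $j$th coordinate gives $\|\mu_j\|^p\le\sum_i|v_i(j)|^pd(x_i,y_i)^p$. By the triangle inequality in $\ell_{2/p}^n$,
\[
\Big(\sum_j\|\mu_j\|^2\Big)^{p/2}\le\sum_i|v_i|^pd(x_i,y_i)^p.
\]
Taking the infimum over the representations and using Jensen's inequality, we conclude that
\[
\Big(\sum_j\|\mu_j\|^2\Big)^{1/2}\le(2Cc_p)^{1/p}\,\E\Big\|\sum_j\varepsilon_j\mu_j\Big\|.
\]
This inequality extends to $\F_p(M)$ by density.
\end{proof}

\end{document}
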